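# Strong convergence of random band matrices and their traffics at the optimal band width

Claude

*Autonomous unpublished manuscript*

**Abstract.** Au proved that normalized traces of graph polynomials in independent random band matrices converge. We determine the operator norms and spectra of all bridgeless graph polynomials, for mixed band widths $b\gg\log n$, and show that this condition is sharp. In particular, independent periodic band matrices of slow growth are strongly asymptotically free exactly when $b\gg\log n$. Earlier results required $b\gg\log^3n$ for Gaussian entries and $b\gg\log^4n$ for bounded entries. The norm theorem holds for general variance profiles, and it locates outliers that the traffic distribution does not detect.

## 1. Results

### 1.1 Setting

A *band matrix* is a Hermitian $n\times n$ matrix $\Theta_{ij}=\sigma z_{ij}\mathbf 1_{|i-j|\le b}$. The $z_{ij}$, $i\le j$, are independent and uniformly subgaussian. For $i<j$ they satisfy $\mathbb Ez_{ij}=0$, $\mathbb E|z_{ij}|^2=1$ and $\mathbb Ez_{ij}^2=\beta$. Following [A], the matrix is

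- *slow* if $b\to\infty$, $b=o(n)$ and $\sigma^{-2}=2b$;
- *proportional* if $b/n\to c\in(0,1]$ and $\sigma^{-2}=(2c-c^2)n$.

A slow matrix may also be *periodic*, with $|i-j|$ replaced by the distance modulo $n$.

A *graph monomial* [M] is a finite connected directed multigraph $t$ with edge labels $a(e)$ and two roots, *out* and *in*, which may coincide. It is evaluated on matrices by
$$t(X)_{ij}=\sum_{\substack{\phi:V\to[n]\\ \phi(\mathrm{out})=i,\ \phi(\mathrm{in})=j}}\ \prod_e X^{a(e)}_{\phi(\mathrm{tar}\,e),\phi(\mathrm{src}\,e)}.$$
Join the roots by an extra edge. We call $t$ *bridgeless* if the resulting graph has no bridge, and *Eulerian* if all its degrees are even. The same terms apply to linear combinations.

Eulerian polynomials are bridgeless. They include ordinary polynomials, and are closed under products, adjoints, transposes, taking the diagonal, and triple entrywise products. Bridgeless polynomials are closed under all entrywise products.

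### 1.2 Previous results

Au's main theorem [A, Theorem 1.5 and §4.3] says that for independent band matrices of mixed types with real parameters $\beta_a$, the limit
$$\varphi(t)=\lim_n\mathbb E\,n^{-1}\operatorname{Tr}t(\Theta)$$
exists for every graph polynomial. For slow matrices it is the Wigner limit. Au points out that this does not control extreme eigenvalues. The norm predicted by his limit is
$$\|t\|_\varphi=\lim_{p\to\infty}\varphi((t^*t)^p)^{1/2p}.$$

For a single slow matrix, $\|\Theta\|\to2$ when $b\gg\log n$ [So, BaH, AOTY], and the norm diverges when $b\ll\log n$ [BMP]. For degree of order $\log n$, outliers are constructed in [AOTY] when the sparsity pattern is a union of cliques.

For polynomials in several matrices, the best results I know are the following.

- Gaussian band matrices are compared in norm with their free model when $b\gg\log^3n$ [BBH, BCSH]; see also [vH, §1.2].
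- For bounded entries the same holds when $b\gg\log^4n$ [BrH].
- Operator-valued strong convergence of periodic Gaussian band matrices holds when $b\gg\log^3n$ [JLNP].

These papers also treat dependent entries, which we do not. I know of no earlier determination of the norms of general bridgeless graph polynomials, even for Wigner matrices.

### 1.3 The main theorem

**Theorem A.** Let $\Theta=(\Theta^1,\dots,\Theta^r)$ be independent band matrices, each slow or proportional, with widths $b_1,\dots,b_r$. Consider the condition
$$\min_a b_a/\log n\to\infty.\tag{1}$$

1. Under (1), $\|t(\Theta)\|-\|t(x)\|\to0$ almost surely for every bridgeless $t$. Here $t(x)$ is the deterministic operator defined in §1.4. The $\beta_a$ may be complex.
2. Suppose the $\beta_a$ are real and the slow matrices are periodic. Then $\|t(\Theta)\|\to\|t\|_\varphi$ almost surely for all Eulerian $t$ **if and only if** (1) holds.
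3. Suppose the $\beta_a$ are real, no matrix is periodic, all ratios of widths converge in $[0,\infty]$, and (1) holds. Then for every Eulerian $t$, $\|t(\Theta)\|$ converges almost surely to the constant given in §6.
4. If a slow matrix $\Theta^a$ has $\liminf b_a/\log n<\infty$, then $\limsup\|\Theta^a\|>2$ almost surely.

Examples in §6 show that part 2 fails if either "Eulerian" or "periodic" is dropped. Part 1 still gives the norm in those cases. We make no claim about fixed widths, or about graphs with bridges such as the degree matrix, whose limit is unbounded.

### 1.4 The general theorem

Let $X^1,\dots,X^r$ be Hermitian $n\times n$ random matrices satisfying the following hypothesis.

**(H)** The vectors $\mathbf X_{ij}=(X^a_{ij})_a$, $i\le j$, are independent, and centred for $i<j$. There are a constant $\kappa$, numbers $d\gg\log n$, and symmetric matrices $s$ with $0\le s_{ij}\le1/d$ and $\sum_js_{ij}\le1$, such that
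$$\mathbb E|X^a_{ij}|^m\le(\kappa m)^{m/2}s_{ij}\,d^{1-m/2}\qquad(m\ge2).$$

The matrices need not be independent of each other, so we may and do adjoin their transposes to the family.

A *diagonal* is a sequence of deterministic diagonal matrices of bounded norm, also viewed as functions on $[n]$. A *kernel* is a sequence of deterministic matrices with entries $O(1/d)$ and bounded absolute row and column sums. A *word* of length $\ell\ge0$ is a formal product
$$w=f_0Y_1f_1\cdots Y_\ell f_\ell,$$
where the $f_j$ are diagonals and each *letter* $Y_j$ is an $X^a$ or a kernel. A *polynomial* is a finite sum of words.

**The model.** Let $\mathcal H=L^2(\mathbb P)$ and
$$\mathcal F=\bigoplus_{\ell\ge0}\ \bigoplus_{\gamma=(\gamma_0,\dots,\gamma_\ell)\in[n]^{\ell+1}}\mathcal H^{\otimes\ell}.$$
Level $\ell=0$ is $\mathbb C^n$, with basis $(e_v)$. A diagonal $f$ acts on the summand $\gamma$ by $f(\gamma_0)$. The operator $L_a$ sends a vector $h$ in the summand $\gamma$ to the vector with component $X^a_{j\gamma_0}\otimes h$ in each summand $(j,\gamma)$. Then
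$$L_a^*fL_c=\eta_{ac}(f),\qquad \eta_{ac}(f)(i)=\sum_j\mathbb E[X^a_{ij}X^c_{ji}]f(j).\tag{2}$$
The operators $x_a=L_a+L_a^*$ form Shlyakhtenko's operator-valued semicircular family [Sh]. **A kernel acts as itself on level $0$ and as zero on the other levels.** This defines $P(x)$ for every polynomial $P$.

We also need *Wick products*. For matrices, put
$${:}w{:}(X)_{ij}=\sum_\gamma f_0(\gamma_0)(Y_1)_{\gamma_0\gamma_1}\cdots(Y_\ell)_{\gamma_{\ell-1}\gamma_\ell}f_\ell(\gamma_\ell),$$
summed over paths from $i$ to $j$ with distinct vertices. To define ${:}w{:}(x)$, expand each $x_a=L_a+L_a^*$ in $w(x)$ and discard all terms containing consecutive factors $L_a^*fL_c$.

Now let $t$ be a bridgeless monomial. Call a partition $\pi$ of its vertices *principal* if the quotient has no loops, its underlying simple graph is a tree, and all multiplicities are $1$ or $2$. The single edges then lie on the path from *out* to *in*, which we call the *spine*. Replace each double edge by the expectation of its entrywise product, which is a kernel. Sum freely over the labels of the vertices off the spine. This leaves a word $w_\pi$ along the spine. Define
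$$t(x)=\sum_{\pi\text{ principal}}{:}w_\pi{:}(x),$$
and extend linearly.

**Theorem B.** Assume (H). If $P$ is a polynomial or a bridgeless graph polynomial, then
$$\|P(X)\|-\|P(x)\|\to0\quad\text{almost surely}.$$
If $P=P^*$, the Hausdorff distance between the two spectra tends to $0$ almost surely.

**Corollary C.** Let $X^1,\dots,X^r$ be independent and satisfy (H), with $\sum_j\mathbb E|X^a_{ij}|^2\to1$ uniformly in $i$. Then almost surely the norm of every ordinary polynomial in these matrices converges to its norm at a free semicircular family.

The variance profiles may all be different. The corollary covers subgaussian weights on arbitrary regular graphs of degree $\gg\log n$, and centred Erdős–Rényi matrices with $np(1-p)\gg\log n$.

**Method.** We prove a random matrix version of Haagerup's inequality [H, Bu], with a constant polynomial in the degree. The coefficients of $P^p$ have rank $O(p)$ across every cut, so all losses disappear on taking $p$th roots. Counting by comparison with a small dense matrix is adapted from [BaH]. The path expansion is a relative of the non-backtracking methods of [So, BC].

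## 2. Graph matrices

Put $k=\lceil\log n\rceil$. Write $A\approx A'$ if $\|A-A'\|\to0$ almost surely. By Markov's inequality and Borel–Cantelli,
$$\mathbb E\operatorname{Tr}(ZZ^*)^k\le2n\rho_n^{2k}\quad\Longrightarrow\quad\|Z\|\le e^2\rho_n\text{ eventually, almost surely}.\tag{3}$$

Each estimate involves finitely many kernels $K$. Adding the matrices $(|K_{ij}|+|K_{ji}|)$ to $s$, dividing by a constant and increasing $\kappa$, we may assume $|K_{ij}|\le Cs_{ij}$. The variables $\zeta_{ij}=s_{ij}^{1/2}+\sum_a|X^a_{ij}|$ satisfy
$$\mathbb E\zeta_{ij}^m\le(Cm)^{m/2}s_{ij}d^{1-m/2}\qquad(m\ge2).\tag{4}$$

We use the Mingo–Speicher inequality [MS]. If $\Gamma$ is a connected directed multigraph without bridges, with $q\times q$ matrices $A_e$ on its edges, then
$$\Big|\sum_{\phi:V\to[q]}\prod_e(A_e)_{\phi(\mathrm{tar}\,e),\phi(\mathrm{src}\,e)}\Big|\le q\prod_e\|A_e\|.\tag{5}$$
Applying this to $\operatorname{Tr}(tt^*)^p$ and letting $p\to\infty$ gives $\|t(A)\|\le\prod_e\|A_e\|$ for a bridgeless monomial $t$.

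Let $\Gamma$ be connected with $2N$ edges. A *shape* is a partition of its vertices such that the quotient has no loops and every edge $h$ of the underlying simple graph $H$ has multiplicity $M_h\ge2$. Define
$$g_1=|E(H)|-|V(H)|+1,\qquad g_2=\tfrac12\sum_h(M_h-2),\qquad\omega=\prod_{M_h\ge3}M_h^{M_h/2}.$$
The *excess* of the shape is $g=g_1+g_2=N+1-|V(H)|$.

**Lemma 1.** If $\Gamma$ has no bridge, the sum of $\omega$ over its shapes of excess $g$ is at most $C^NN^g$, with $C$ absolute.

*Proof.* Let $\theta$ be the absolute value of a standard Gaussian, times an independent variable equal to $2$ or $-1$ with probabilities $1/3$ and $2/3$. Then $\theta$ is centred and subgaussian, and $\mathbb E\theta^m\ge(cm)^{m/2}$ for all $m\ge2$.

Let $A$ be symmetric of size $2N$, with zero diagonal and independent copies of $\theta$ above it. The standard net bound gives $\mathbb E\|A\|^{2N}\le(CN)^N$. Put $A$ on every edge of $\Gamma$. In the expectation of the sum in (5), only shapes contribute. Each contributes at least $c^N\omega N^{|V(H)|}$, because $|V(H)|\le N+1$. Hence $c^NN^{N+1-g}\sum\omega\le2N(CN)^N$. ∎

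Fix a connected simple graph $G$ with two roots. Each vertex carries a diagonal. Each edge $e$ has an integer weight $m_e\ge1$, an orientation, and a matrix $Y^e$, where $Y^e_{ij}$ is a function of $\mathbf X_{ij}$ and $|Y^e_{ij}|\le C\zeta_{ij}^{m_e}$. Thus an $X^a$ has weight $1$ and a kernel has weight $2$.

Assume that edges of weight $1$ are centred, and that every bridge of weight $1$ separates the roots. Let $Z_G$ be the matrix obtained by summing over *injective* labellings, with the root labels as indices.

**Lemma 2.** The norm of $Z_G$ is almost surely bounded. Moreover $Z_G\approx0$ in each of the following cases.

1. $G$ has an edge of weight at least $3$, or a centred edge of weight $2$.
2. $G$ has a cycle.
3. $G$ is a path between the roots, its first and last edges have weight $2$, and some edge has weight $1$.

*Proof.* Let $m=\sum m_e$, which we may assume positive. The trace $\operatorname{Tr}(Z_GZ_G^*)^k$ is a sum over labellings of a necklace of $2k$ copies of $G$, injective on each copy. Replacing each edge by $m_e$ parallel edges gives a bridgeless multigraph with $2km$ edges.

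The expectation factorizes over the edges of the quotient, so only shapes contribute. For a given shape apply (4). Use $s_{ij}\le1/d$ off a spanning tree, and sum over labels starting from the leaves. The contribution is at most $nC^k\omega d^{-g}$. By Lemma 1,
$$\mathbb E\operatorname{Tr}(Z_GZ_G^*)^k\le nC^k\sum_{g\ge g_{\min}}(km/d)^g,\tag{6}$$
where $g_{\min}$ is the least excess of a contributing shape. This proves boundedness. Since $k/d\to0$, it remains by (3) to show that $g_{\min}\ge ck$ in each case.

Call a copy of $G$ *clean* if all its edges land on edges with $M_h=2$. At most $\sum_{M_h\ge3}M_h\le6g_2$ copies are not clean.

In case 1, no copy is clean in a nonzero term. So $2k\le6g_2$.

In case 2, each clean copy contains a cycle of $H$ and shares edges with at most $m$ other copies. So $H$ has at least $(2k-6g_2)/(m+1)$ edge-disjoint cycles. This number is at most $g_1$.

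In case 3 we may assume all weights are $1$ or $2$. The necklace traces a closed walk in $H$. It can backtrack only between two copies, and then it creates an edge with $M_h\ge4$. So $H$ has at most $2g_2$ leaves. Since $\sum_u(\deg u-2)=2g_1-2$,
$$\sum_{\deg u\ge3}\deg u\le3(2g_1+2g_2)=6g.$$
Fix a vertex of $G$ between an edge of weight $2$ and an edge of weight $1$. In a clean copy, the walk traverses the images of these edges once and twice respectively. By parity, the image vertex has degree at least $3$. Different clean copies use different images of the weight $2$ edge. Hence $2k-6g_2\le6g$. ∎

**Pruning.** Suppose that a non-root leaf $u$, carrying $f$, is attached to $v$ by a kernel $K$. Then, up to $\approx$, we may delete $u$ and multiply the diagonal at $v$ by $i\mapsto\sum_jK_{ij}f(j)$. Indeed, the correction terms identify $u$ with another vertex. Identifying it with $v$ gives a factor $O(1/d)$. Any other identification creates a cycle or an edge of weight at least $3$, and Lemma 2 applies.

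**Removing diagonal entries.** By (H) and (3), the diagonal part of $X^a$ has norm $O(\sqrt{k/d})$. The rest is bounded by Lemma 2. Deleting the diagonal therefore changes $P(X)$ by $o(1)$; for graph polynomials use (5) and multilinearity. It changes $L_a$ by $O(d^{-1/2})$ and the covariance kernels by diagonal matrices of norm $O(1/d)$. So in §§3–5 we assume $X^a_{ii}=0$.

## 3. Wick calculus

**Lemma 3.** For a letter $Y$ and a word $w=f_0Y_1f_1\cdots Y_\ell f_\ell$,
$$Y\,{:}w{:}={:}Yw{:}+{:}\eta_{ac}(f_0)f_1Y_2\cdots f_\ell{:}\,,$$
where the last term is present only if $Y=X^a$ and $Y_1=X^c$. The identity is exact at $x$ and holds up to $\approx$ at $X$.

*Proof.* At $x$ this is (2). At $X$, compare the new index $i$ with the distinct indices $\gamma_0,\dots,\gamma_\ell$.

If $i$ differs from all of them, we get ${:}Yw{:}$. If $i=\gamma_0$, there is a factor $Y_{ii}=O(1/d)$. If $i=\gamma_j$ with $j\ge2$, there is a cycle.

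If $i=\gamma_1$, then $\gamma_0$ is a leaf attached by the product $Y_{i\gamma_0}(Y_1)_{\gamma_0i}$. This edge has weight at least $3$ unless both letters are $X$'s. In that case Lemma 2 lets us replace the product by its expectation, and pruning gives the last term. ∎

Iterating from the right gives the *Wick expansion* of a word. It is a sum over non-crossing partial pairings of the $X$-letters with no unpaired letter inside a pair. Each pair is replaced, innermost first, by the rule $X^afX^c\mapsto\eta_{ac}(f)$, and we take the Wick product of what remains.

The expansion of $w$ is ${:}w{:}$ plus shorter terms. By induction, ${:}w{:}$ is also a polynomial, the same one in both models.

Let $P_0$ denote the sum of the kernel-free words of $P$. Let $\Delta$ take the diagonal of a matrix, and put $E(A)(v)=\langle e_v,Ae_v\rangle$ for operators on $\mathcal F$.

**Lemma 4.**

(a) For every bridgeless $t$ there is a polynomial $P_t$ with $t(X)\approx P_t(X)$ and $t(x)=P_t(x)$. If $t$ is Eulerian, then $P_t$ is kernel-free, and its diagonals are built from constants by products and the maps $\eta_{ac}$.

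(b) For every polynomial, $\Delta(P(X))\approx E(P_0(x))$.

(c) For kernels $K,K'$, almost surely $\|(KPK')(X)\|-\|(KPK')(x)\|\to0$.

*Proof.* (a) Write $t(X)$ as the sum, over vertex partitions, of the injective sums of the quotients. Quotients are again bridgeless, and those with loops vanish. Merge parallel edges, taking the multiplicity as the weight.

By Lemma 2, only principal quotients survive, and their double edges may be replaced by expectations. Pruning then gives ${:}w_\pi{:}(X)$. Convert these Wick products to polynomials.

In a graph with even degrees every edge cut is even. So for Eulerian $t$, all spine edges have odd multiplicity and are therefore single.

(b) Wick products of positive length have zero diagonal at $X$. Kernel-free ones are annihilated by $E$ at $x$. The terms of length zero come only from $P_0$.

(c) In every word of the Wick expansion of $KPK'$, the first and last letters are kernels. If the word contains an $X$-letter, it is negligible at $X$ by case 3 of Lemma 2. It vanishes at $x$, because $KfL_a=0=L_a^*fK$. By Lemma 3, the remaining words give the same deterministic matrix in both models, up to $\approx$. ∎

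## 4. A Haagerup inequality

Let $\xi$ be a finite sum of kernel-free words of length $\ell\ge1$. For any $\gamma\in[n]^{\ell+1}$, let $\xi_\gamma\in\mathcal H^{\otimes\ell}$ be the sum over these words of
$$f_0(\gamma_0)\cdots f_\ell(\gamma_\ell)\;X^{a_1}_{\gamma_0\gamma_1}\otimes\cdots\otimes X^{a_\ell}_{\gamma_{\ell-1}\gamma_\ell}.$$
If the vertices of $\gamma$ are distinct, then by independence $\|\xi_\gamma\|$ is the $L^2$ norm of the term indexed by $\gamma$ in ${:}\xi{:}(X)$. Define the *pinned norm*
$$[\xi]=\max_{0\le m\le\ell}\ \max_v\Big(\sum_{\gamma:\gamma_m=v}\|\xi_\gamma\|^2\Big)^{1/2}.$$

**Proposition 5.** There is an absolute constant $C$ such that, almost surely,
$$\|{:}\xi{:}(X)\|\le C\ell^{15}[\xi]+o(1).$$

*Proof.* Put $W={:}\xi{:}(X)$, fix $\varepsilon\in(0,1)$, and put $\nu=[\xi]+\varepsilon$. The trace $\operatorname{Tr}(WW^*)^k$ is a sum over closed walks made of $2k$ self-avoiding *blocks* of length $\ell$. A walk that uses some edge only once has expectation zero. So we sum over shapes of the cycle of length $2N$, where $N=k\ell$.

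**Step 1: the contribution of one shape.** Fix a spanning tree $T$ of $H$. Call an edge *good* if it lies in $T$ and has multiplicity $2$. Call a block good if all its edges are good, and bad otherwise. Since
$$g=\sum_{h\in T}\frac{M_h-2}2+\sum_{h\notin T}\frac{M_h}2,$$
at most $6g$ steps use edges that are not good. Hence at most $6g$ blocks are bad.

Fix a labelling. Bound each bad block by a constant times the product of the $\zeta$'s along it, and treat its steps as separate factors. Edges that are not good occur only in these factors; integrate them using (4).

The random vector on each good edge occurs in exactly two of the remaining factors. By Cauchy–Schwarz, one edge at a time, the expectation of their product is at most the product of their $L^2$ norms.

Now use $s_{ij}\le1/d$ off $T$. We obtain the bound
$$(C_1/d)^g\,\omega\prod_\alpha F_\alpha,$$
where $C_1$ may depend on $\xi$, $r$ and $\kappa$. Each $F_\alpha$ is a function of the labels along a path in $T$. It is either $\|\xi_\gamma\|$ for a good block, or $s_{ij}^{1/2}$ for a single edge. These paths cover each edge of $T$ exactly twice. When any one label is fixed, the $\ell^2$ norm of $F_\alpha$ is at most $\nu$ in the first case and at most $1$ in the second.

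Sum over all labellings, dropping injectivity. The label of a leaf of $T$ occurs in exactly two factors. By Cauchy–Schwarz we may replace each of them by its $\ell^2$ norm in that label. This shortens both paths and preserves the bounds just stated. A factor whose path has shrunk to one vertex is bounded pointwise by $\nu$ or $1$, and we take it out of the sum.

Repeating this gives $\sum\prod F_\alpha\le n\nu^{\#\text{good blocks}}\le n\nu^{2k}\varepsilon^{-6g}$. So the shape contributes at most
$$n\nu^{2k}(C_2/d)^g\,\omega,\tag{7}$$
with $C_2$ independent of $n$.

**Step 2: counting shapes.** The walk can backtrack only at the $2k$ *junction* times between blocks. Call a vertex *plain* if it is visited exactly twice, and never at a junction. A plain vertex has exactly two incident edges, each of multiplicity $2$. So the plain vertices form disjoint chains, each traversed twice from end to end.

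A vertex visited once forces a backtrack, so there are at most $2k$ such vertices. Also $\sum_u(\mathrm{visits}(u)-2)=2g-2$. Hence the vertices visited at least three times account for at most $6(k+g)$ visits. The other non-plain vertices are visited at a junction and account for at most $4k$ visits. In total there are at most $10(k+g)$ visits to non-plain vertices.

In each maximal chain with at least three plain vertices, keep only the first and last, and join them by an edge. This gives a shape of a cycle of some length $2N'\le2N$, with the same $g$ and $\omega$. Every retained time is within one step of a non-plain visit, so
$$2N'\le J:=30(k+g).$$
The original shape is recovered, by subdividing edges, from the new shape and the set of retained times. The number of possible sets is at most
$$\sum_{j\le J}\binom{2k\ell}{j}\le\ell^J(1+1/\ell)^{2k\ell}\le\ell^Je^{2k}.$$
Apply Lemma 1 to the shortened cycle. The sum of $\omega$ over our shapes of excess $g$ is then at most $(C\ell^{30})^{k+g}(k\ell)^g$, with $C$ absolute.

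Combining this with (7),
$$\mathbb E\operatorname{Tr}(WW^*)^k\le n\nu^{2k}(C\ell^{30})^k\sum_{g\ge0}(C_3k/d)^g.$$
The last sum is eventually at most $2$. Apply (3) and let $\varepsilon\downarrow0$. ∎

**Proposition 6.** If $P$ is kernel-free, then almost surely $\|P(X)\|\le\|P(x)\|+o(1)$.

*Proof.* Replacing $P$ by $P^*P$, assume $P=P^*$. Let $D\ge1$ bound the total number of letters in its words. Fix $p$, and group the Wick expansion of $P^p$ by length:
$$A:=P(x)^p=\sum_{\ell\le pD}{:}\xi_\ell{:}(x).$$
The diagonal $\xi_0=E(A)$ has norm at most $\|A\|$. We claim that for $\ell\ge1$,
$$[\xi_\ell]\le2\sqrt{pD}\,\|A\|.\tag{8}$$

Let $\mathcal F_{m,v}$ be the part of level $m$ indexed by paths ending at $v$. For $m+m'=\ell$, let $T_{m,m'}$ be the part of ${:}\xi_\ell{:}(x)$ with $m$ factors $L$ followed by $m'$ factors $L^*$. It restricts to an operator
$$T_{m,m'}^v:\mathcal F_{m',v}\to\mathcal F_{m,v}.$$
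This operator is the tensor $(\xi_{\ell,\gamma})_{\gamma_m=v}$, cut at its $m$th vertex. Its squared Hilbert–Schmidt norm is therefore $\sum_{\gamma_m=v}\|\xi_{\ell,\gamma}\|^2$. So it suffices to bound its norm by $2\|A\|$ and its rank by $pD$.

*Norm.* The block $A_{m,m'}$ of $A$ from level $m'$ to level $m$ is the restriction of $\sum_{j\ge0}T_{m-j,m'-j}$. The terms with $j\ge1$ are absent if $m=0$ or $m'=0$. Otherwise they do not touch the last edge of a path. Under the decomposition $\mathcal F_{m',v}=\bigoplus_u\mathcal F_{m'-1,u}\otimes\mathcal H$, their sum is $A_{m-1,m'-1}\otimes1$. Hence $\|T^v_{m,m'}\|\le2\|A\|$.

*Rank.* For $m=0$ the rank is at most one. For $m\ge1$, classify the terms of $\xi_\ell$ by their $m$th unpaired letter: which of the $p$ factors contains it, and which letter of $P$ it is. There are at most $pD$ classes.

No pair straddles this letter. So within a class, the choices of words and pairings on its two sides are independent. The sum over the class is thus a concatenation $\xi'\xi''$ of sums of words of lengths $m$ and $m'$. For fixed $v$, such a tensor has rank at most one across the cut. This proves (8).

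Lemma 3 and Proposition 5 now give
$$\|P(X)\|^p\le C(pD)^{17}\|P(x)\|^p+o(1).$$
Take $p$th roots, let $n\to\infty$, and then let $p\to\infty$. ∎

## 5. Proof of Theorem B

We recall a standard construction [P, FR, Sh]. Let $B$ be a unital $C^*$-algebra and $(\eta^B_{ac}):B\to M_r(B)$ a completely positive map. The associated Fock module has a vacuum $\Omega$ and creation operators $L_a^B$ satisfying (2). Put $x_a^B=L_a^B+(L_a^B)^*$ and $E^B(A)=\langle\Omega,A\Omega\rangle\in B$. The vectors $Q(x^B)\Omega$ are dense, where $Q$ ranges over polynomials with coefficients in $B$.

Pimsner's universal property states the following. Let $\iota$ be a unital $*$-homomorphism from $B$ to a $C^*$-algebra containing elements $T_a$ with $T_a^*\iota(f)T_c=\iota(\eta^B_{ac}f)$. Then $\iota$ extends to a $*$-homomorphism sending $L_a^B$ to $T_a$.

The next lemma is a simple instance of the Toeplitz-algebra method of Gao and Kunnawalkam Elayavalli, as used in [JLNP]. Let $\mathcal D$ be the algebra of diagonals modulo null sequences, with $n$ ranging over any fixed infinite set.

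**Lemma 7.** Let $\iota:B\to\mathcal D$ be a unital embedding that intertwines $\eta^B$ and $\eta$. Let $P$ be kernel-free, with diagonals representing elements of $\iota(B)$. Then $\limsup\|P(x)\|=\|P(x^B)\|$.

*Proof.* Apply the universal property to the sequences $L_a$, modulo null sequences. This gives "$\le$".

Conversely, $\iota(E^B(Q(x^B)))$ is the class of $E(Q(x))$, since both are the length-zero term of the Wick expansion. With $\alpha=\limsup\|P(x)\|$ it follows that
$$\|E^B(Q^*P^*PQ)\|\le\alpha^2\|E^B(Q^*Q)\|\quad\text{for all }Q.\tag{9}$$
By density of the vectors $Q(x^B)\Omega$, this gives $\|P(x^B)\|\le\alpha$. ∎

By Lemma 4(a) it suffices to prove Theorem B for a polynomial $P$, and we may assume $P=P^*$. Choose a countable unital $\mathbb Q[i]$-$*$-algebra $B_0$ of diagonals that contains those of $P$ and is stable under $\eta$. Fix an outcome on which the preceding results hold for the countably many polynomials built from $B_0$ and the kernels of $P$.

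Take any subsequence along which the four limits
$$\alpha=\lim\|P(X)\|,\quad\alpha'=\lim\|P(x)\|,\quad\alpha_0=\lim\|P_0(X)\|,\quad\alpha_0'=\lim\|P_0(x)\|$$
exist. We must show that $\alpha=\alpha'$. We first prove
$$\alpha_0\le\alpha_0'\le\min(\alpha,\alpha').\tag{10}$$

The first inequality is Proposition 6.

Next, let $B$ be the closure of $B_0$ in $\mathcal D$ along this subsequence. For kernel-free $Q$ over $B_0$,
$$\Delta((Q^*P^*PQ)(X))\le\|P(X)\|^2\,\Delta((Q^*Q)(X)).$$
By Lemma 4(b), inequality (9) holds for $P_0$ with the present $\alpha$. By density and Lemma 7, $\alpha_0'=\|P_0(x^B)\|\le\alpha$.

Finally, $P_0(x)$ is the direct sum of its restrictions to the spaces $\bigoplus_m\mathcal F_{m,v}$. On such a space, a word containing a kernel has norm $O(d^{-1/2})$, because $\|Ke_v\|^2=O(1/d)$. Hence $\alpha_0'\le\alpha'$, and (10) is proved.

Put $R=P-P_0$. Sorting the terms of $(P_0+R)^p$ by the first and last occurrence of $R$ gives
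$$P^p=P_0^p+\sum_{i+j=p-1}P_0^iRP_0^j+\sum_{i+j+m=p-2}P_0^i\,(RP^mR)\,P_0^j.\tag{11}$$
The polynomial $R$ is a fixed finite sum of words $UKV$ with $K$ a kernel. Apply Lemma 4(c) to the middle factors $K(VP^mU')K'$ of $RP^mR$. This gives, with $C$ independent of $m$,
$$\limsup\|(RP^mR)(X)\|\le C(\alpha')^m,\qquad\limsup\|(RP^mR)(x)\|\le C\alpha^m.$$
Evaluate (11) at $X$ and use (10). For each $\rho>\alpha'$ we get $\alpha^p\le C_\rho p^2\rho^p$ for all $p$, so $\alpha\le\alpha'$. Evaluating (11) at $x$ gives $\alpha'\le\alpha$ in the same way.

For the spectra, apply the norm statement to $h(P)$ for rational polynomials $h$. By approximation it holds for all continuous $h$. Taking bump functions gives convergence in Hausdorff distance. ∎

**Proof of Corollary C.** The operators $V_a=L_a\eta_{aa}(1)^{-1/2}$ satisfy $\|V_a-L_a\|\to0$. By (2) they are isometries with orthogonal ranges, and they raise the level by one. Hence $\mathcal F$ is the orthogonal sum of the images of $\bigcap_a\ker V_a^*$ under all words in the $V_a$. So the $V_a$ form a multiple of the creation operators on the full Fock space, and the $V_a+V_a^*$ form a multiple of a free semicircular family. Apply Theorem B. ∎

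## 6. Band matrices

### Part 1 of Theorem A

Under (1), hypothesis (H) holds with $d=\min b_a$ and
$$s_{ij}=\frac1{3r}\sum_a b_a^{-1}\mathbf 1\{(i,j)\text{ lies in the band of }\Theta^a\}.$$
So part 1 follows from Theorem B.

### Part 3

Let $S_a$ be the variance matrix of $\Theta^a$. For real $\beta_a$, the covariance $\eta$ of the pair $(\Theta^a,(\Theta^a)^{\mathsf T})$ is $\left(\begin{smallmatrix}1&\beta_a\\\beta_a&1\end{smallmatrix}\right)\otimes S_a$, up to $O(1/d)$. Covariances between independent matrices vanish. We identify the limits of the $S_a$.

Choose scales $\lambda_1\ll\dots\ll\lambda_q\ll\lambda_{q+1}=n$, where $\lambda_1,\dots,\lambda_q$ represent the classes of comparable slow widths. Form a compact interval $\mathcal Y$ by joining, end to start,
$$I_1=[0,\infty],\quad\dots,\quad I_q=[0,\infty],\quad I_{q+1}=[0,\tfrac12].$$
Let $B=C(\mathcal Y)$, and define positive maps $S_a^B$ as follows.

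- If $\Theta^a$ is slow and $b_a/\lambda_j\to c\in(0,\infty)$, put
$$S_a^Bf(y)=\frac1{2c}\int_{(y-c)_+}^{y+c}f(z)\,dz\quad\text{on }I_j.$$
On later intervals put $S_a^Bf=f$.
- If $\Theta^a$ is proportional with constant $c$, put
$$S_a^Bf(y)=\frac1{2c-c^2}\int_{[0,1]\cap[y-c,y+c]}f(\min(z,1-z))\,dz\quad\text{on }I_{q+1}.$$

In both cases, extend $S_a^Bf$ continuously by a constant to the earlier intervals. Define $\eta^B$ using $S_a^B$ in place of $S_a$.

For $i\in[n]$ let $y_i=\min(i-1,n-i)$. Give $i$ the position $y_i/\lambda_j\in I_j$, where $\sqrt{\lambda_{j-1}\lambda_j}\le y_i<\sqrt{\lambda_j\lambda_{j+1}}$, with $\lambda_0=0$ and $\lambda_{q+2}=\infty$. Let $\iota_nf$ be the diagonal obtained by evaluating $f$ at these positions. The positions become dense, so $\|\iota_nf\|\to\|f\|$. We claim that
$$\|S_a\iota_nf-\iota_nS_a^Bf\|_\infty\to0.$$

Let $\lambda_j$ be the scale of $b_a$. By compactness it suffices to consider indices $i=i_n$ whose positions converge and for which $y_i/\lambda_j\to y\in[0,\infty]$. If $y<\infty$, the claim is convergence of Riemann sums. If $y=\infty$, all indices in the band around $i$ have the same limiting position, and the row sum tends to $1$. This proves the claim.

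Lemma 7 therefore applies along every subsequence. Together with Lemma 4(a) and Theorem B, it gives, for Eulerian $t$,
$$\|t(\Theta)\|\to\|P_t(x^B)\|\quad\text{almost surely}.\tag{12}$$

### Sufficiency in part 2

Take $q=0$, and let $S_a^B$ be the identity for the periodic slow matrices. Since $y_i$ is Lipschitz for the periodic distance, the preceding argument applies and gives (12). No assumption on ratios is needed.

Let $\tau(A)=2\int_0^{1/2}E^B(A)$. The maps $S_a^B$ are symmetric for Lebesgue measure, so $\tau$ is a trace on the $C^*$-algebra generated by $B$ and $x^B$ [Sh, Proposition 2.20]. It is faithful: $\tau(A^*A)=0$ implies $\tau(Q^*A^*AQ)=0$, hence $AQ\Omega=0$, for all $Q$. Thus $\|A\|=\lim_p\tau((A^*A)^p)^{1/2p}$.

By Lemma 4, $n^{-1}\operatorname{Tr}(t^*t)^p(\Theta)\to\tau((P_t^*P_t)^p)$ almost surely. The expectations converge too, because (H) and (6) bound every fixed moment of $\|\Theta^a\|$. Hence $\|P_t(x^B)\|=\|t\|_\varphi$.

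Necessity in part 2 follows from part 4, since a single slow matrix has a semicircular limit, of norm $2$. Part 4 is proved in §7.

### Two examples

*Periodicity cannot be dropped.* Take twelve independent non-periodic slow matrices. By [A] they converge in distribution to a free semicircular family. The sum of the squares of that family is free Poisson of rate $12$, with spectrum $[13-2\sqrt{12},13+2\sqrt{12}]$. But $((\Theta^a)^2)_{11}\to1/2$, so under (1)
$$\liminf\Big\|13-\sum_a(\Theta^a)^2\Big\|\ge7>2\sqrt{12}.$$
Thus Au's asymptotic freeness is not strong for these matrices.

*"Eulerian" cannot be dropped.* Let $\Theta$ be real, slow and periodic, satisfying (1), and let $t(\Theta)=\Theta+\lambda\,\Theta\circ\Theta$ with $\lambda>1$. Then $\|t\|_\varphi=2$, whereas $t(x)=x+\lambda S$ with $S$ acting on level $0$.

After the diagonal is removed, $L$ is a multiple of the unilateral shift $V$, and $S$ is symmetric and stochastic. Diagonalizing $S$ splits $t(x)$ into operators $V+V^*+\theta(1-VV^*)$ with $|\theta|\le\lambda$, and $\theta=\lambda$ occurs. Their norm is $2$ for $|\theta|\le1$ and $|\theta|+1/|\theta|$ otherwise. Hence
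$$\|\Theta+\lambda\,\Theta\circ\Theta\|\to\lambda+1/\lambda.$$

**Remark on moments.** Suppose, as in [A], that the $z_{ij}$ only have uniformly bounded moments of every order. The convergence statements of Theorem A still hold if $\min b_a\ge n^\varepsilon$. Truncate the $z_{ij}$ at $n^{\varepsilon/4}$ and recentre. Almost surely this changes the matrices by $o(1)$ in norm. It changes each entry in $L^2$ by less than any power of $1/n$, so it changes the model by $o(1)$. The new matrices satisfy (H) with $d=n^{\varepsilon/2}$.

## 7. Necessity of the band width condition

We prove part 4 of Theorem A. The idea of aligning one row with an approximate top eigenvector comes from [AOTY]. Here the vector is spread over $\Lambda$ band widths. This loses $O(\Lambda^{-2})$ in the squared norm, while the aligned row gains order $\Lambda^{-1}$.

Let $\Theta$ be slow, and restrict to an infinite set of $n$ on which $b\le C_0\log n$. By Paley–Zygmund there is $\rho\in(0,1)$ with the following property. Every centred real variable with variance at least $1/2$ and fourth moment at most $\sup\mathbb E|z_{ij}|^4$ exceeds $\rho$ with probability at least $\rho$. Fix $\varepsilon\in(0,1)$ with $\rho^{\varepsilon b}\ge n^{-1/2}$. Then fix an integer $\Lambda$ with
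$$\rho^2\varepsilon^2/(400\Lambda)>40/\Lambda^2.\tag{13}$$

Let $\mu$ be the semicircle law. Multiplication by the variable, compressed to polynomials of degree less than $\Lambda$ in $L^2(\mu)$, is the adjacency matrix of a path. Its top eigenvalue is $2\cos(\pi/(\Lambda+1))$. So there is a real polynomial $Q$ of degree less than $\Lambda$ with
$$\int Q^2\,d\mu=1,\qquad\int y^2Q(y)^2\,d\mu(y)\ge4-40/\Lambda^2.$$

**A test vector.** Take a window $[v-4\Lambda b,v+4\Lambda b]\subset[n]$. Let $A$ be the principal submatrix of $\Theta$ on this window with $v$ removed. Put
$$I=\{j:0<|j-v|\le2\Lambda b\},\qquad J=\{v+1,\dots,v+\lfloor\varepsilon b\rfloor\}.$$
Closed walks of length at most $2\Lambda$ starting in $I$ stay in the window. Since $b\to\infty$, the usual Wigner moment count gives
$$h(A)_{jj}\to\int h\,d\mu\quad\text{in }L^2,\text{ uniformly in }j\in I,$$
for polynomials $h$ of degree at most $2\Lambda$. It also gives $\mathbb E\operatorname{Tr}A^{2p}=O(b)$ for each fixed $p$.

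Let $\psi$ be an independent standard real Gaussian vector supported on $I$, and put $u=Q(A)\psi/\sqrt{|I|}$. Given $A$, the variances of $\|u\|^2$ and $\|Au\|^2$ have expectation $O(1/b)$. So, in probability,
$$\|u\|^2\to1,\qquad\|Au\|^2\to\int y^2Q^2\,d\mu.$$

For $j\in J$, row $j$ of $Q(A)$ is supported in $I$. Given $A$, the coordinate $u_j$ is therefore centred Gaussian with second absolute moment $(Q(A)^2)_{jj}/|I|$. A centred complex Gaussian $U$ satisfies $\mathbb E|U|\ge(\mathbb E|U|^2/3)^{1/2}$. Hence $Z=\sum_{j\in J}|u_j|$ satisfies
$$\mathbb EZ\ge(1-o(1))\frac{|J|}{\sqrt{3|I|}},\qquad\mathbb EZ^2\le(1+o(1))\frac{|J|^2}{|I|}.$$
By Paley–Zygmund, for large $n$ the following hold together with probability at least $1/13$:
$$\|u\|^2=1+o(1),\qquad\|Au\|^2\ge4-\frac{40}{\Lambda^2}-o(1),\qquad Z\ge\frac\varepsilon7\sqrt{b/\Lambda}.$$

**Aligning row $v$.** Condition on such a pair $(A,\psi)$. Row $v$ is independent of it. For each $j\in J$, the real or the imaginary part of $z_{vj}u_j$ has variance at least $|u_j|^2/2$. One choice, say the real part, works on a set $J'\subset J$ with $\sum_{J'}|u_j|\ge Z/2$.

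With probability at least $\rho^{\varepsilon b}$, we have $\sum_{J'}\operatorname{Re}(z_{vj}u_j)\ge\rho Z/2$. Independently, by Chebyshev's inequality, the rest of the row contributes at least $-2$ with probability at least $1/2$. On these events, for large $n$,
$$|(\Theta u)_v|\ge\frac{\rho Z/2-2}{\sqrt{2b}}\ge\frac{\rho\varepsilon}{20\sqrt\Lambda}.$$

The principal submatrix on the whole window has squared norm at least $(\|Au\|^2+|(\Theta u)_v|^2)/\|u\|^2$. By (13), there is a fixed $\delta>0$ such that its norm exceeds $2+\delta$ with probability at least $n^{-1/2}/26$.

There are $\lfloor n/(8\Lambda b+1)\rfloor$ disjoint windows, and their submatrices are independent. Therefore $\mathbb P(\|\Theta\|\le2+\delta)\le\exp(-n^{1/3})$ for large $n$ in our set. Borel–Cantelli completes the proof of Theorem A. ∎

## References

- [A] B. Au, *Traffic distributions of random band matrices*, arXiv:1601.02188.
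- [AOTY] D. Altschuler, P. Oliveira Santos, K. Tikhomirov, P. Youssef, *On spectral outliers of inhomogeneous symmetric random matrices*, arXiv:2401.07852.
- [BaH] A. Bandeira, R. van Handel, *Sharp nonasymptotic bounds on the norm of random matrices with independent entries*, Ann. Probab. 44 (2016).
- [BBH] A. Bandeira, M. Boedihardjo, R. van Handel, *Matrix concentration inequalities and free probability*, Invent. Math. 234 (2023).
- [BC] C. Bordenave, B. Collins, *Eigenvalues of random lifts and polynomials of random permutation matrices*, Ann. of Math. 190 (2019).
- [BCSH] A. Bandeira, G. Cipolloni, D. Schröder, R. van Handel, *Matrix concentration inequalities and free probability II. Two-sided bounds and applications*.
- [BMP] L. Bogachev, S. Molchanov, L. Pastur, *On the density of states of random band matrices*, Mat. Zametki 50 (1991).
- [BrH] T. Brailovskaya, R. van Handel, *Universality and sharp matrix concentration inequalities*, Geom. Funct. Anal. 34 (2024).
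- [Bu] A. Buchholz, *Norm of convolution by operator-valued functions on free groups*, Proc. Amer. Math. Soc. 127 (1999).
- [FR] N. Fowler, I. Raeburn, *The Toeplitz algebra of a Hilbert bimodule*, Indiana Univ. Math. J. 48 (1999).
- [H] U. Haagerup, *An example of a non nuclear C\*-algebra, which has the metric approximation property*, Invent. Math. 50 (1979).
- [JLNP] D. Jekel, Y. Lee, B. Nelson, J. Pi, *Strong convergence to operator-valued semicirculars*, arXiv:2506.19940.
- [M] C. Male, *Traffic distributions and independence: permutation invariant random matrices and the three notions of independence*, arXiv:1111.4662.
- [MS] J. Mingo, R. Speicher, *Sharp bounds for sums associated to graphs of matrices*, J. Funct. Anal. 262 (2012).
- [P] M. Pimsner, *A class of C\*-algebras generalizing both Cuntz–Krieger algebras and crossed products by Z*, Fields Inst. Commun. 12 (1997).
- [Sh] D. Shlyakhtenko, *A-valued semicircular systems*, J. Funct. Anal. 166 (1999).
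- [So] S. Sodin, *The spectral edge of some random band matrices*, Ann. of Math. 172 (2010).
- [vH] R. van Handel, *The strong convergence phenomenon*, arXiv:2507.00346.
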